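\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\oV}{\overline{V}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
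\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dbslash}{/\!\!/}

\begin{document}
\title[Noncommutative resolutions of Marsden-Weinstein reductions]
{Noncommutative resolutions of Marsden-Weinstein reductions and of
singular symplectic moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 16G20; Secondary 14A22, 14D20, 53D20}

\begin{abstract}
We show that every Marsden-Weinstein reduction for representations of a
quiver has a twisted noncommutative crepant resolution. By gluing, we
construct such resolutions globally for the singular moduli spaces of
sheaves on K3 and abelian surfaces which were shown by Kaledin, Lehn and
Sorger to have no symplectic resolution, and for the analogous Higgs
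moduli spaces and character varieties.
\end{abstract}
\maketitle

\section{Introduction}
We work over the complex numbers. Given a quiver $Q$ with vertex set $I$
and a vector $\alpha\in\N^I$, let $\mu$ be the moment map for the action of
\[
G=\bigl(\prod_{i\in I}\GL(\alpha_i)\bigr)/\C^*
\]
on the space $\Rep(\overline{Q},\alpha)$ of representations of the double
of $Q$. For $\lambda\in\C^I$ with $\lambda\cdot\alpha=0$, the
\emph{Marsden-Weinstein reduction}
\[
N(\lambda,\alpha)=\mu^{-1}(\lambda)\dbslash G,
\]
taken with its reduced structure, parametrizes the semisimple modules of
dimension $\alpha$ for the deformed preprojective algebra $\Pi^\lambda$.
We write $(-,-)$ for the symmetric bilinear form of $Q$, we set
$p(\alpha)=1-\frac12(\alpha,\alpha)$, and we write $\Sigma_\lambda$ for
the set of dimension vectors of simple $\Pi^\lambda$-modules.

Crawley-Boevey \cite{CBdec} proved that any nonempty $N(\lambda,\alpha)$
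is a product of symmetric products of varieties $N(\lambda,\sigma)$ with
$\sigma\in\Sigma_\lambda$. These varieties are normal \cite{CBnorm} and
have symplectic singularities \cite{BS}, so they are Gorenstein. If
$\sigma$ is indivisible, or if $\sigma=2\beta$ with $p(\beta)=2$, then
$N(\lambda,\sigma)$ has a symplectic resolution. For the other terms there
is in general no symplectic resolution, or equivalently no crepant
resolution \cite{KLS,BS}. We show here that there is always a
noncommutative one.

Following \v{S}penko and Van den Bergh \cite{SV}, \cite[Section 2.1]{Vicm},
a \emph{twisted noncommutative crepant resolution} of a normal Gorenstein
variety $X$ is a coherent sheaf of $\cO_X$-algebras $\Lambda$ which is
maximal Cohen-Macaulay, is Azumaya in codimension one, and has finite
global dimension on each affine open set. The word `twisted' means that
the Brauer class of $\Lambda$ at the generic point need not be trivial.
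Our first result is as follows.

\begin{thm}\label{t:quiver}
For any $Q$, $\lambda$ and $\alpha$, the variety $N(\lambda,\alpha)$, if
nonempty, has a twisted noncommutative crepant resolution.
\end{thm}

The basic example without a symplectic resolution is $N(0,m)$ for the
quiver with one vertex and $g$ loops, where $g,m\ge2$ and
$(g,m)\neq(2,2)$. It is a local model for each of the following spaces.

(a) The moduli space of $H$-semistable sheaves with Mukai vector $mv$ on a
projective K3 or abelian surface. Here, as in \cite{KLS}, $v$ is primitive
with $\langle v,v\rangle=2g-2$; either $v$ has positive rank, or it has
rank zero, effective first Chern class and nonzero Euler characteristic;
and the polarization $H$ is $mv$-general.

(b) The moduli space of semistable Higgs bundles of rank $m$ and degree
zero on a smooth projective curve of genus $g$.

(c) The $\GL(m)$-character variety of a closed oriented surface of
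genus $g$.

None of these has a symplectic resolution \cite{KLS,Tir,BSchar}. Our main
result is that the local noncommutative resolutions can be glued.

\begin{thm}\label{t:global}
If $g,m\ge2$ and $(g,m)\neq(2,2)$, then each of the moduli spaces $M$ in
\textup{(a)}, \textup{(b)} and \textup{(c)} has a twisted noncommutative
crepant resolution $\Lambda$.
\end{thm}

In case (a) the variety $M$ is projective with trivial dualizing sheaf.
The reduced trace identifies $\Lambda$ with its $\cO_M$-dual, since both
are reflexive, and every coherent $\Lambda$-module is perfect. Thus
Grothendieck duality gives the following consequence.

\begin{cor}\label{c:serre}
In case \textup{(a)}, the bounded derived category of coherent
$\Lambda$-modules is Ext-finite, and its Serre functor is the shift by
$\dim M$.
\end{cor}

The closest earlier work is that of P\u{a}durariu and Toda \cite{PT}. For
K3 surfaces they constructed smooth and proper `reduced quasi-BPS
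categories', whose Serre functors are trivial \'etale locally on $M$, and
they raised the question of the relation with noncommutative crepant
resolutions. Their construction gives a category rather than a sheaf of
algebras. Ours is independent of it, and we do not prove that the two are
equivalent. Nor do we decide whether the twist can be removed. Twisted
resolutions for quotients of quasi-symmetric representations, with no
moment map equation, were found by \v{S}penko and Van den Bergh \cite{SV}.
A primitive central character plays a key role in both of these works, as
it does here.

When there is a symplectic resolution, noncommutative ones were
constructed by Bezrukavnikov and Kaledin \cite{BK,Kal}, by quantizing the
resolution in positive characteristic and lifting. We follow their
strategy, but the finiteness of the global dimension has to come from a
different source. We use $D$-modules on $\Rep(Q,\alpha)$ with a primitive
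central character, analogues of Lusztig's cuspidal character sheaves for
special linear groups. They vanish at all decomposable representations,
and we show in Section~\ref{s:dmod} that they are the modules for a
homologically smooth algebra.

The passage from local to global is not formal: a factorial nodal
threefold has untwisted noncommutative crepant resolutions \'etale
locally, but not Zariski locally \cite{Dao}. We show that the local
resolutions are compatible (Section~\ref{s:local}), and that their classes
in $K$-theory extend to $M$ (Sections \ref{s:taut} and \ref{s:classes}).
We then glue by taking kernels of general maps, adapting de Jong's proof
\cite{dJ} of Gabber's theorem on the Brauer group. For the gluing of
commutative crepant resolutions, see \cite{KS}.

\section{Preliminary results}\label{s:prelim}
Until the end of Section~\ref{s:lift} we assume that
\begin{equation}\label{e:hyp}
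\alpha=m\beta\in\Sigma_0,\quad \text{$\beta$ is indivisible},\quad
m\ge2,\quad p(\beta)\ge2,\quad (p(\beta),m)\neq(2,2).
\end{equation}
We write $V=\Rep(Q,\alpha)$, $\oV=\Rep(\overline{Q},\alpha)$, $\g$ for the
Lie algebra of $G$, and $\z$ for the space of all $\lambda$ with
$\lambda\cdot\alpha=0$. By \cite[Theorem 1.2]{CBmm}, for each
$\lambda\in\z$ the scheme $\mu^{-1}(\lambda)$ is a reduced and irreducible
complete intersection of codimension $\dim G$, whose general element is a
simple module. By \cite[Corollary 5.7]{CBmm},
\begin{equation}\label{e:ineq}
(\gamma,\alpha-\gamma)\le-2\quad\text{whenever $0<\gamma<\alpha$.}
\end{equation}

Let $W=\bigoplus_i\C^{\alpha_i}$ and $n=\dim W$, and define
\[
R=\C[N(0,\alpha)],\qquad B=(\C[\mu^{-1}(0)]\otimes\End W)^G .
\]
Choose $\theta\in\Z^I\cap\z$ which is not orthogonal to any $\gamma$ with
$0<\gamma<\alpha$, except for multiples of $\beta$. Let $Y$ be the
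quotient of the $\theta$-semistable locus in $\mu^{-1}(0)$, and let
$U\subseteq Y$ be the quotient of the $\theta$-stable locus, on which $G$
acts freely. Thus $U$ is smooth of dimension $2p(\alpha)$, and
$Y\to N(0,\alpha)$ is projective and is an isomorphism over the simple
locus. Let $\cB$ be the sheaf on $Y$ given by the invariant sections of
$\cO\otimes\End W$.

\begin{lem}\label{l:codim}
The complement of $U$ in $Y$ has codimension at least $6$. The non-simple
locus in $N(\lambda,\alpha)$ has codimension at least $6$ for general
$\lambda\in\z$, and at least $2$ for all $\lambda\in\z$.
\end{lem}

\begin{proof}
Stable modules of dimension $\gamma$ depend on $2p(\gamma)$ parameters.
Setting $c=p(\beta)-1$, we have $p(k\beta)=1+ck^2$. Thus the direct sums
of $s\ge2$ stable modules of dimensions $m_i\beta$ form a set of
codimension at least
\[
2\bigl(1-s+2c\sum_{i<j}m_im_j\bigr).
\]
If $s=2$ then $cm_1m_2\ge2$ by \eqref{e:hyp}, and if $s\ge3$ then
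$\sum_{i<j}m_im_j\ge s$. This gives the first two assertions. The last one
holds since each representation type has even dimension
\cite[Theorem 1.3]{CBmm}.
\end{proof}

\begin{lem}\label{l:vanish}
The $R$-module $B$ is maximal Cohen-Macaulay, $H^0(U,\cB)=B$, and
$H^i(U,\cB)=0$ for $1\le i\le3$. The same holds after reduction modulo any
sufficiently large prime.
\end{lem}

\begin{proof}
Let $\nu$ be a nontrivial one-parameter subgroup of $G$. Write $\|X\|$ for
the sum of the positive $\nu$-weights of a representation $X$, and let
$b>0$ be the largest $\nu$-weight of $\End W$. Lift $\nu$ so that it acts
on $W$, and let $\gamma_t$ be the dimension vector of the sum of the
weight spaces with weights $>t$. By \eqref{e:ineq},
\[
\|\oV\|-2\|\g\|=-\int(\gamma_t,\alpha-\gamma_t)\,dt\ge2b .
\]
It follows that all $\nu$-weights of $X_j=\bigwedge^j\g\otimes\End W$ have
absolute value strictly less than $\eta=\|\oV\|-\|\g\|$.

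We use two known results. The first is Van den Bergh's criterion
\cite{Vcm}, \cite[Section 4.4]{SV}, in the following special case. Let $L$
be a self-dual representation of a connected reductive group $H$, having a
stable point. If the weights of $X$ have absolute value less than
$\|L\|-\|\mathfrak h\|$ for every nontrivial one-parameter subgroup of
$H$, then $(\C[L]\otimes X)^H$ is maximal Cohen-Macaulay. This applies to
$X_j$ with $L=\oV$. It also applies to the Luna slice $L$ at any closed
orbit in the $\theta$-semistable locus $\oV^{ss}$, for the stabilizer $H$
is connected, stable points are dense, and
$L\oplus\g\cong\oV\oplus\mathfrak h$. Thus the sheaves of covariants given
by the $X_j$ are maximal Cohen-Macaulay on $\oV\dbslash G$ and on
$\oV^{ss}\dbslash G$.

The second is the quantization theorem \cite{Tel}, \cite[Theorem 3.29]{HL}.
It says that the invariant cohomology of $\cO\otimes X$ is the same on
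$\oV$ and on $\oV^{ss}$, provided that the weights of $X$ are less than
$\eta$ for the one-parameter subgroups defining the unstable strata. This
too applies to the $X_j$.

The Koszul complex resolves $\cO_{\mu^{-1}(0)}\otimes\End W$ by the
sheaves $\cO\otimes X_j$. Its length $\dim G$ is the codimension of
$N(0,\alpha)$ in $\oV\dbslash G$, and of $Y$ in $\oV^{ss}\dbslash G$. On
taking invariants, we deduce that $B$ and $\cB$ are maximal
Cohen-Macaulay, and that $R\Gamma(Y,\cB)=B$. By generic flatness these
facts, and the codimension of $Y\setminus U$, are preserved modulo large
primes. The assertions now follow from Lemma~\ref{l:codim} and the exact
sequence for local cohomology.
\end{proof}

Since $\cO_U$ is a direct summand of $\cB|_U$, the corresponding
statements hold for $R$ and $\cO_U$.

\section{Equivariant $D$-modules}\label{s:dmod}
Let $\tilde G$ be the group of elements of $\prod_i\GL(\alpha_i)$ which
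have determinant $1$ on $W$. It is connected, and $G=\tilde G/Z$, where
$Z$ is the group of $n$th roots of unity. We call a nonzero representation
$X$ of $\tilde G$ \emph{primitive} if $Z$ acts on it by a faithful
character. For example $W$ is primitive.

Let $D$ be the ring of differential operators on $V$. If $X$ is primitive,
define
\[
A(X)=\bigl((D\otimes\End X)/(D\otimes\End X)\Phi(\g)\bigr)^G,
\qquad \Phi(\xi)=\xi_V\otimes1+1\otimes\xi_X .
\]
The aim of this section is the following result.

\begin{pro}\label{p:smooth}
The algebra $A=A(W)$ has finite projective dimension as a bimodule.
\end{pro}

We need some lemmas. Let $a:G\times V\to V\times V$ be the map sending
$(g,x)$ to $(x,gx)$. A faithful character of $Z$ defines a rank one local
system on $G$, and we denote by $\cL$ its pullback to $G\times V$.

\begin{lem}\label{l:clean}
The natural map $Ra_!\cL\to Ra_*\cL$ is an isomorphism.
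\end{lem}

\begin{proof}
The cocharacter lattice of the diagonal torus of $G$ is
$\Z^n/\Z(1,\dots,1)$. The hyperplanes on which two coordinates are equal
define a smooth complete fan, refining the Weyl chambers. Its rays are
generated by the characteristic vectors of the nonempty proper subsets $J$
of $\{1,\dots,n\}$. Let $\overline G$ be the corresponding toroidal
embedding of $G$, see \cite[Section 6.2]{BrK}. It is smooth and complete.
It is covered by the $G\times G$-translates of an open set which is the
product of two opposite maximal unipotent subgroups and the toric variety
for the part of the fan in one Weyl chamber. In particular the boundary is
a normal crossing divisor.

The loop in $G$ given by $J$ lifts to a path in $\tilde G$ from $1$ to the
scalar $\exp(-2\pi i|J|/n)$, which is not $1$. Thus our local system has
nontrivial monodromy around every boundary divisor.

Sending $g$ to its graph defines a $G\times G$-equivariant map from $G$ to
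a Grassmannian of subspaces of $V\oplus V$. No weight of $V$ changes sign
on any cone of the fan, so this map extends to the toric variety, and
hence to $\overline G$. We obtain a vector bundle on $\overline G$, whose
total space contains $G\times V$ as the complement of a normal crossing
divisor. The map $a$ extends to a proper map on this total space, and
because of the monodromy, the $!$-extension and the derived $*$-extension
of $\cL$ to it coincide.
\end{proof}

\begin{lem}\label{l:simple}
If $e=\dim G+\dim V$, then $Ra_*\cL[e]$ is a simple perverse sheaf.
\end{lem}

\begin{proof}
Let $V_d$ be the set of points of $V$ whose stabilizer has dimension $d$.
The fibres of $\mu^{-1}(0)\to V$ over $V_d$ have dimension
$\dim V-\dim G+d$. Since $\mu^{-1}(0)$ is irreducible of dimension
$2\dim V-\dim G$, the set $V_0$ is dense, and $\dim V_d<\dim V-d$ for
$d>0$. Stabilizers are connected, so $a$ is birational onto its image.

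Over $a(G\times V_d)$ the fibres of $a$ have dimension $d$, so the stalks
of $Ra_!\cL[e]$ lie in degrees between $-e$ and $2d-e$. For $d>0$ this set
has dimension
\[
\dim V_d+\dim G-d<e-2d .
\]
Thus for $i>-e$ the $i$th cohomology sheaf has support of dimension less
than $-i$. By Lemma~\ref{l:clean} the Verdier dual is $Ra_!\cL^{-1}[e]$,
so it satisfies the same condition. Therefore $Ra_!\cL[e]$ is the
intersection complex of a rank one local system on a dense open subset of
the image of $a$.
\end{proof}

For any representation $X$ of $\tilde G$, let $P_X=D\otimes_{U(\g)}X$.
This is a $\tilde G$-equivariant $D$-module, and for any other one $M$ we
have $\Hom(P_X,M)=\Hom_{\tilde G}(X,M)$. Since the components of $\mu$
form a regular sequence, the Chevalley-Eilenberg complex
$D\otimes\bigwedge\g\otimes X$ is a resolution of $P_X$, and
$\gr P_X=\C[\mu^{-1}(0)]\otimes X$. In particular $P_X\ne0$ if $X\neq0$.

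\begin{lem}\label{l:generate}
If $X$ and $X'$ are primitive, with the same character of $Z$, then
$P_{X'}$ is a quotient of a direct sum of copies of $P_X$.
\end{lem}

\begin{proof}
We may suppose that $X$ and $X'$ are irreducible. The $D$-module direct
image of the structure sheaf under $\tilde G\times V\to V\times V$ is
obtained by averaging the delta module of the diagonal over $\tilde G$,
acting on the second factor. In degree zero it is therefore
$D\otimes_{U(\g)}\C[\tilde G]$, with the first copy of $D$ acting by left
multiplication. (Changing sides introduces a character of $G$, but this is
absorbed by $\C[\tilde G]$.)

Let $K$ be the summand given by our character of $Z$. As a module for the
first copy of $D$, it is a direct sum of modules $P_{X''}$, and $P_X$ and
$P_{X'}$ both occur. By Lemma~\ref{l:simple} and the Riemann-Hilbert
correspondence, $K$ is a simple $D\otimes D$-module. The sum of the images
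of all maps $P_X\to K$ is nonzero, and is stable under the second copy of
$D$, so it is all of $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:smooth}]
We have $A(X)=\End(P_{X^*})^{op}$. Since $G$ is reductive, the left and
right ideals generated by $\Phi(\g)$ have the same invariants, so
transposition gives $A^{op}\cong A(W')$, where $W'$ is the tensor product
of $W^*$ with a character of $G$. Thus $A\otimes A^{op}$ is the opposite
endomorphism algebra of $P=P_{W^*}\boxtimes P_{W'^*}$. It is noetherian,
since $\gr A=B$.

Consider the unbounded derived category of $D$-modules on the stack
$[V^2/\tilde G^2]$, as in \cite{DG}, and let $\mathsf D$ be the direct
summand on which $Z^2$ acts by the same character as on $P$. Because of
the Chevalley-Eilenberg resolution, $P$ is induced from a vector bundle on
the stack. Thus $R\Hom(P,-)$ is the functor of taking a
$\tilde G^2$-multiplicity space, which is $t$-exact and commutes with
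direct sums. By Lemma~\ref{l:generate} it kills no nonzero object of
$\mathsf D$. Therefore $P$ is a compact generator, and $\mathsf D$ is
equivalent to the derived category of $A\otimes A^{op}$-modules. Finitely
generated modules correspond to coherent $D$-modules, so it suffices to
show that any coherent $M$ in $\mathsf D$ is compact.

By \cite[Section 9.2]{DG}, a coherent $M$ is compact provided that the
functor $\Gamma_{dR}(M\otimes^!-)$ commutes with direct sums. By
\cite[Section 10.2]{DG}, $\Gamma_{dR}$ has this property on any stack of
finite type whose stabilizers have unipotent identity components. Stratify
$V$ by smooth invariant subvarieties, each consisting only of
indecomposable or only of decomposable representations. Our functor is a
finite extension of the corresponding functors for the $!$-restrictions of
$M$ to products of two strata. The stabilizer of an indecomposable has
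unipotent identity component, so it is enough to see that the restriction
vanishes if either stratum consists of decomposables.

Suppose that $x=x'\oplus x''$, with summands of total dimensions
$n',n''>0$, and let $d=\gcd(n',n'')$. The stabilizer of $x$ in $\tilde G$
contains the torus which acts on the summands as $t^{n''/d}$ and
$t^{-n'/d}$. Taking $t$ of order $n/d$, we find a nontrivial element of
$Z$ in this torus. A connected group of automorphisms acts trivially on
the fibres of a $D$-module, whereas this element acts by a scalar other
than $1$. Thus the restriction has zero fibre at every geometric point, as
required.
\end{proof}

\section{Reduction modulo a prime and lifting}\label{s:lift}
All of the varieties above have models over a ring $S=\Z[1/d]$, which we
enlarge when necessary. Let $\ell$ be a sufficiently large prime and let
$\F=\F_\ell$. The next lemma is a version with matrix coefficients of a
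construction in \cite{BFG}.

\begin{lem}\label{l:modl}
There is an Azumaya algebra $\cA$ on $U_\F$ with $H^1(\cA)=H^2(\cA)=0$,
such that $H^0(\cA)$ is a maximal Cohen-Macaulay $R_\F$-module and has
finite global dimension.
\end{lem}

\begin{proof}
Let $D_\hbar$ be the graded Weyl algebra, with generators in degree $1$
and commutators $[\partial,x]=\hbar$. Let $J$ be the quotient of
$D_\hbar\otimes\End W$ by the left ideal generated by the elements
$\Phi(\xi)=\xi_V\otimes1+\hbar\otimes\xi_W$. The components of $\mu$ form
a regular sequence over $S$ and over $\F$, so in both cases $J$ has no
$\hbar$-torsion, and $J/\hbar J=\cO(\mu^{-1}(0))\otimes\End W$.

Let $A_\hbar=J_S^G$. After enlarging $S$ a finite set of generators of
$B_S$ lifts to $A_\hbar$, so that $A_\hbar/\hbar A_\hbar=B_S$. Now
$A_S=A_\hbar/(\hbar-1)$ is a flat $S$-form of $A$, and
$A_S\otimes A_S^{op}$ is noetherian. By Proposition~\ref{p:smooth}, some
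finitely generated syzygy of the bimodule $A_S$ becomes projective over
$\Q$, and so we may assume that it is projective. Thus $A_S\otimes\F$ has
finite global dimension.

Now work over $\F$. The algebra $D_\hbar$ is finite over the central
subalgebra $\F[\oV^{(1)}][\hbar]$, where $(1)$ denotes the Frobenius
twist, and it is Azumaya where $\hbar\ne0$. The elements
$\Phi(\xi)^\ell-\hbar^{\ell-1}\Phi(\xi^{[\ell]})$ are the components of
$\mu^{(1)}$, so $J$ is a $G$-equivariant coherent sheaf on
$\mu^{-1}(0)^{(1)}\times\mathbb A^1$. Restrict it to the stable locus,
take invariants for the Frobenius kernel $G_1$, and descend along the
action of $G^{(1)}$. This gives a graded coherent sheaf of algebras
$\cA_\hbar$ on $U^{(1)}\times\mathbb A^1$.

Since $G_1$ acts freely on the stable locus, $H^1(G_1,J/\hbar J)$ vanishes
there. Thus $\hbar$ acts surjectively, hence bijectively, on the coherent
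sheaf $H^1(G_1,J)$. It follows that $\cA_\hbar/\hbar\cA_\hbar$ is the
Frobenius direct image of $\cB|_U$. In particular $\cA_\hbar$ is locally
free of positive rank along $\hbar=0$.

Let $\cA$ be the restriction of $\cA_\hbar$ to $\hbar=1$. \'Etale locally
on the stable locus in $\mu^{-1}(0)^{(1)}$ we can write
$D\otimes\End W=\sEnd(L)$, and $\Phi$ makes $L$ a bundle of restricted
$\g$-modules. Normal ordering identifies $D$, equivariantly, with the
Frobenius direct image of $\cO_{\oV}$. As $G_1$ acts freely, the fibres of
$\sEnd(L)$ are projective $G_1$-modules. The same then holds for $L$,
which is a summand of $L\otimes\sEnd(L)$. Hence $L^\g$ is a subbundle, the
left ideal generated by $\Phi(\g)$ is its annihilator, and the pullback of
$\cA$ is
\[
\sHom(L^\g,L)^\g=\sEnd(L^\g).
\]
Using the grading, we see that $\cA_\hbar$ is locally free everywhere. Its
rank is therefore positive, and $\cA$ is Azumaya.

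Since $Y\setminus U$ has codimension at least $6$, Grothendieck's
finiteness theorem \cite[Expos\'e VIII]{SGA} shows that $H^i(\cA_\hbar)$
is a finitely generated graded $R^{(1)}[\hbar]$-module for $i\le3$. For
$1\le i\le3$, multiplication by $\hbar$ is surjective by
Lemma~\ref{l:vanish}, so these groups vanish. The map
$A_\hbar\otimes\F\to H^0(\cA_\hbar)$ is an isomorphism modulo $\hbar$,
hence an isomorphism, and $H^0(\cA_\hbar)$ is maximal Cohen-Macaulay
because $B_\F$ is. The result follows on setting $\hbar=1$, since
$U^{(1)}=U$ over the prime field.
\end{proof}

\begin{pro}\label{p:main}
If \eqref{e:hyp} holds, then $N(\lambda,\alpha)$ has a twisted
noncommutative crepant resolution for every $\lambda\in\z$. It is Azumaya
on the simple locus, and for $\lambda=0$ it is graded, compatibly with a
positive multiple of the usual grading of $R$.
\end{pro}

\begin{proof}
Let $\mathcal R=\C[\mu^{-1}(\z)]^G$. It is graded and flat over $\C[\z]$,
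with fibres $\C[N(\lambda,\alpha)]$, so it is Cohen-Macaulay. Write $z$
for a set of linear coordinates on $\z$, and let $\mathfrak n=(\ell,z)$.
The quotient of the $\theta$-stable locus in $\mu^{-1}(\z)$ is smooth over
$S[\z]$. Let $U_j$ be its reduction modulo $\mathfrak n^j$, so that
$U_1=U_\F$.

The obstructions to lifting $\cA$ successively to Azumaya algebras $\cA_j$
on the $U_j$ lie in direct sums of copies of $H^2(\cA/\cO)$. This group is
zero, since $H^2(\cA)=0$ and $H^3(U_\F,\cO)=0$. As $H^1(\cA)=0$, the
algebras $H^0(\cA_j)$ form a compatible system of flat deformations of
$H^0(\cA)$. Their limit is finite over the $\mathfrak n$-adic completion
of $\mathcal R_S$. Let $\Lambda'$ be its base change to the completion
$\mathcal R'$ of $\mathcal R_S$ at the ideal generated by $\ell$ and the
elements of positive degree.

Now $\ell,z$ is a central regular sequence in the radical of $\Lambda'$,
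and the quotient is a completion of $H^0(\cA)$. Thus $\Lambda'$ is maximal
Cohen-Macaulay, and $\Lambda'/(z)$ has finite global dimension. The
non-Azumaya locus of $\Lambda'$ meets the zero set of $\mathfrak n$ inside
the non-simple locus, so it has codimension at least two.

Choose an embedding of $\Q_\ell$ in $\C$. It gives a flat map from
$\mathcal R'$ to the completion $\hat{\mathcal R}$ of $\mathcal R$ at the
origin. Let $\hat\Lambda$ be the base change of $\Lambda'$. It has the
same three properties. (For the global dimension, localize at the prime
generated by the elements of positive degree, and take a finite projective
resolution of the quotient by the radical. This quotient remains
semisimple over $\C$.) On the regular locus $U'$ of
$\Spec\hat{\mathcal R}$ the algebra $\hat\Lambda$ is locally free, so its
non-Azumaya locus is defined there by a determinant, and is therefore
empty.

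By Lemma~\ref{l:codim} the complement of $U'$ has codimension at least
three, so $H^0(U',\hat\Lambda)=\hat\Lambda$ and $H^1(U',\hat\Lambda)=0$.
The local extensions of the Euler derivation to $\hat\Lambda|_{U'}$ form a
torsor under $\hat\Lambda/\cO$, which is a summand of $\hat\Lambda$. Thus
there is a global extension. Replacing it by its semisimple part on each
finite-dimensional quotient $\hat\Lambda/\m^j\hat\Lambda$, we may assume
that it is semisimple. The sum of its eigenspaces is then a $\C$-graded
finite $\mathcal R$-algebra $\Lambda$ with completion $\hat\Lambda$.
Applying a $\Q$-linear projection $\C\to\Q$ and rescaling, we make the
grading integral.

The algebra $\Lambda$ is maximal Cohen-Macaulay and is Azumaya on the
simple locus, and $\Lambda/(z)$ has finite global dimension, since for
graded algebras these properties can be checked at the origin. In
particular $\Lambda$ is free over $\C[\z]$. Its fibre at $\lambda$ thus
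has a filtration, bounded below, with associated graded algebra
$\Lambda/(z)$. This fibre has all of the required properties.
\end{proof}

\section{Proof of Theorem \ref{t:quiver}}
If $\Lambda$ and $\Lambda'$ are twisted noncommutative crepant resolutions
of affine varieties $X$ and $X'$, then $\Lambda\otimes\Lambda'$ is one for
$X\times X'$. If $\dim X\ge2$, then the symmetric group $S_k$ acts freely
in codimension one on $X^k$, so the skew group algebra
$\Lambda^{\otimes k}\rtimes S_k$ is one for $S^kX$. Thus by
\cite[Theorem 1.1]{CBdec} we may assume that $\alpha\in\Sigma_\lambda$. We
may also assume that $\alpha$ is imaginary, for otherwise
$N(\lambda,\alpha)$ is a point. By \cite[Theorem 5.8]{CBmm} and
\cite[Lemma 2.1]{CBdec}, admissible reflections reduce us to the case when
$\alpha$ is in the fundamental region. Write $\alpha=m\beta$ with $\beta$
indivisible.

If $m=1$ or $(p(\beta),m)=(2,2)$, the result is a known consequence of
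Kaledin's theorem, as we briefly recall. Take the quotient of
$\mu^{-1}(\z)$ for a general stability parameter, and in the second case
blow up its singular locus. This gives a smooth $\C^*$-equivariant family
over $\z$. Its fibre at $\lambda$ is a symplectic resolution of
$N(\lambda,\alpha)$, see \cite{BS}, and its fibre at $0$ is a conical
symplectic resolution. The latter has an equivariant tilting bundle
\cite{Kal}. Having no higher self-extensions, this bundle extends
equivariantly to the family. It restricts to a tilting bundle on each
fibre, and its endomorphism algebra is a noncommutative crepant resolution
\cite[Section 3.2]{Vicm}.

Otherwise $m\ge2$, and $p(\beta)\ge2$ by \cite[Proposition 1.2]{CBdec}. By
\cite[Theorem 8.1]{CBmm}, a vector in the fundamental region which is not
in $\Sigma_0$ is isotropic or has a component equal to $1$. Thus
\eqref{e:hyp} holds, and Proposition~\ref{p:main} applies. \qed

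\section{Local structure of the moduli spaces}\label{s:local}
For the rest of the paper $M$ is as in Theorem~\ref{t:global}, $Q$ has one
vertex and $g$ loops, and $N=N(0,m)$. Now $Y=N$, and $U$ is the simple
locus. Let $\Lambda$ be the graded resolution of $N$ given by
Proposition~\ref{p:main}. Modules are coherent right modules, points are
closed unless called generic, and a hat denotes completion at a point.

The varieties $M$ and $N$ are good moduli spaces for the corresponding
moduli stacks. The stack over $M$ has a vector bundle $\cU$, whose fibre
at an object is the space of sections of a fixed large twist in case (a),
the fibre at a base point in case (b), and the underlying vector space in
case (c). Write its rank as $rm$. On the stack over $N$ we define $\cU$ to
be the bundle given by $W^{\oplus r}$.

\begin{lem}\label{l:brauer}
There is $j\ge1$ such that, if $\cC$ is the direct image of
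$\sEnd(\cU^{\otimes j})$ on $N$, then $\Lambda=\sEnd_\cC(E)$ for some
reflexive $\cC$-module $E$ which is locally projective on $U$.
\end{lem}

\begin{proof}
The complement of the simple locus $V^s$ in $V$ has codimension at least
$(g-1)(m-1)\ge2$. It follows that $\Br(V^s/G)$ is generated by the class
of $\End W$, see \cite{RS}. The cotangent bundle of $V^s/G$ has the same
Brauer group, and is a dense open subset of the smooth variety $U$. Thus
$\Br(U)$ is also generated by this class. For suitable $j$ we can
therefore find $E$ on $U$, and we take its direct image on $N$.
\end{proof}

We define $\cC$ on $M$ by the same formula.

A point $y$ of $M$ or $N$ has \emph{type} $\tau=(k_1,m_1;\dots;k_s,m_s)$
if it represents $\bigoplus_iS_i^{k_i}$, where the $S_i$ are
non-isomorphic and stable, and $S_i$ has Mukai vector $m_iv$, or rank or
dimension $m_i$, as appropriate. A \emph{numbered} point is a point
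together with such a numbering of the $S_i$. The numbered points form
finite \'etale covers $\tilde M_\tau$ and $\tilde N_\tau$ of the strata
$M_\tau$ and $N_\tau$. They are open subsets of products of smaller moduli
spaces, and these are irreducible by \cite[Section 4]{KLS},
\cite[Section 11]{Sim} and \cite{CBmm}. Thus each stratum is irreducible,
and has all points of type $(m,1)$ in its closure.

Let $H=\prod_i\GL(k_i)$ and $E_{ij}=\Ext^1(S_i,S_j)$. These spaces have
dimensions $(2g-2)m_im_j+2\delta_{ij}$, which depend only on $\tau$. Let
$\mu_\tau$ be the moment map for the action of $H$ on
\[
\oV_\tau=\bigoplus_{i,j}E_{ij}\otimes\Hom(\C^{k_i},\C^{k_j}).
\]
By \cite[Theorem 5.11]{Dav}, the point $y$ and the origin in
$\mu_\tau^{-1}(0)\dbslash H$ have a common \'etale neighbourhood, over
which the moduli stack is isomorphic to $[\mu_\tau^{-1}(0)/H]$, compatibly
with the stabilizers. Near a closed orbit a vector bundle is determined by
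its fibre, so we may assume that $\cU$ corresponds to the representation
$\bigoplus_i(\C^{k_i})^{rm_i}$. We call this the \emph{local model}.

It follows that there are \'etale maps $M\leftarrow T\to N$, with $T$
affine (not necessarily connected) and $T\to M$ surjective, and an
isomorphism over $T$ between the two stacks and their bundles $\cU$. We
fix these, choosing them so that some point $x\in M$ of type $(m,1)$
corresponds to the origin of $N$. Types and numberings can be read off
from the action of the stabilizer on the fibre of $\cU$, so they agree
on $T$.

By the \emph{germ} at $y$ we mean the stack over $\Spec\hat\cO_y$,
together with $\cU$. An isomorphism of germs induces an isomorphism of the
algebras $\hat\cC_y$.

\begin{lem}\label{l:auto}
If $y\in N$, then any automorphism of the germ at $y$ which preserves the
numbering fixes the isomorphism class of each direct summand $X$ of
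$\hat E_y$.
\end{lem}

\begin{proof}
We use the local model. The automorphism fixes each representation
$\C^{k_i}$ up to isomorphism, so it is inner on $H$. It is therefore
induced by an $H$-equivariant automorphism of the completed coordinate
ring of $\mu_\tau^{-1}(0)$. The choice of its lift to $\cU$ only changes
the resulting automorphism of $\hat\cC_y$ by an inner one.

Its linear part belongs to the group $L$ of $H$-equivariant linear
automorphisms of $\oV_\tau$ which preserve the span of the components of
$\mu_\tau$. We claim that $L$ is connected. An equivariant linear map is
given by automorphisms of $\oV_\tau^H$, of the $E_{ij}$ with $i\neq j$,
and of the $E_{ii}$ with $k_i\ge2$. The invariant components of $\mu_\tau$
are the forms $\sum_{i<j}(c_i-c_j)t_{ij}$ with $c_i\in\C$, where $t_{ij}$
is given by the perfect pairing of $E_{ij}$ with $E_{ji}$. An element of
$L$ must therefore multiply each $t_{ij}$ by a scalar. No $t_{ij}$ is
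zero, so on considering three indices at a time we see that the scalars
are equal. If $k_i\ge2$, then $\mathfrak{sl}(k_i)$ occurs just once among
the components of $\mu_\tau$. Thus the automorphism of $E_{ii}$ is a
symplectic similitude, with the same multiplier. Conversely these
conditions suffice. Hence $L$ is an extension of $\C^*$ by a product of
general linear and symplectic groups (or, at a simple point, a general
linear group), and the claim follows.

An automorphism with trivial linear part is pro-unipotent. Thus we may
assume that our automorphism of $\hat\cC_y$ is $\exp\xi$, where $\xi$ is a
derivation preserving $\hat\cO_y$ and $\m_y$. On the simple locus $X$ is
locally projective, so $\xi$ lifts locally to an operator on $X$
satisfying the Leibniz rule. The obstruction to a global lift lies in the
first cohomology of $\sEnd_\cC(X)$ on the simple locus. This vanishes by
Lemma~\ref{l:codim}, since $\End(X)$ is a summand of the maximal
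Cohen-Macaulay module $\hat\Lambda_y$. As $X$ is reflexive, we obtain an
operator $\nabla$ on $X$. Now $\exp\nabla$ is defined on each $X/\m_y^kX$,
and gives the required isomorphism.
\end{proof}

\begin{lem}\label{l:compat}
Any isomorphism between the germs at two numbered points
$y,y'\in\tilde N_\tau$ which preserves the numbering takes $\hat E_y$ to a
module isomorphic to $\hat E_{y'}$. The induced bijection between the
isomorphism classes of indecomposable summands does not depend on the
isomorphism.
\end{lem}

\begin{proof}
By Lemma~\ref{l:auto} it suffices to find one such isomorphism taking
$\hat E_y$ to $\hat E_{y'}$. Since $\tilde N_\tau$ is connected we may
work in the local model, which is the product of the stratum $\oV_\tau^H$
and a transverse factor. The coordinate vector fields $\partial/\partial
t_i$ on $\oV_\tau^H$ act on $\cC$. As in the previous proof, they lift to
operators $\nabla_i$ on $E$ over an affine \'etale neighbourhood.

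Applying Taylor's formula in one variable at a time, we see that
$\hat E_y$ is the pullback of its restriction to the formal transverse
slice at $y$. If $I$ is the ideal of the stratum, then the $\nabla_i$ give
compatible connections on the sheaves $E/I^kE$ over the stratum, and they
commute with the transverse part of $\cC$. Parallel transport along a path
thus identifies the restrictions of $E$ to the formal slices at $y$
and $y'$.
\end{proof}

We record two consequences. First, if $t\in T$ lies over $y\in M$, then
the set $\cT_y$ of isomorphism classes of indecomposable summands of the
$\hat\cC_y$-module $\hat E_t$ depends only on $y$. For numbered points of
type $\tau$, in $M$ or in $N$, these sets are all canonically identified
with one set of \emph{labels}.

Second, parallel transport shows that the pullback of $\Lambda$ to
$\tilde N_\tau$ is a locally trivial bundle of algebras, and by the lemma
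there is no monodromy on its simple modules. Its quotient by the radical
is thus a product of Azumaya algebras $\Lambda_\kappa$ on $\tilde N_\tau$,
one for each label $\kappa$.

\section{Tautological classes}\label{s:taut}
The fibres of $\cU$ at the $S_i$ define a torsor for $\prod_i\PGL(rm_i)$
on $\tilde M_\tau$, and another on $\tilde N_\tau$. We call the associated
vector bundles \emph{tautological}. The two torsors agree over $T$, for
the corresponding Azumaya algebras are obtained by restricting the direct
image of $\sEnd(\cU)$ and factoring out the radical.

We prove the following analogue of the Kirwan surjectivity theorem of
McGerty and Nevins \cite{MN}. The proof is an elementary version of
dimensional reduction; compare \cite{Isik}. We write $G_0$ for the
Grothendieck group of coherent sheaves, tensored with $\Q$, and we use its
equivariant localization sequence and homotopy invariance \cite{Tho}.

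\begin{pro}\label{p:taut}
The group $G_0(\tilde N_\tau)$ is spanned by the tautological bundles.
\end{pro}

\begin{proof}
In this proof let $m\ge1$ be arbitrary, and let $C$ be the simple locus in
$\mu^{-1}(0)\subseteq\oV=\mathfrak{gl}(m)^{2g}$. We claim that for any
variety $X$ the map
\begin{equation}\label{e:kirwan}
G_0(X)\otimes R(\GL(m))\to G_0^{\GL(m)}(X\times C)
\end{equation}
is surjective, where $R(-)$ denotes the representation ring. Take the part
on which scalars act trivially, and apply this to one factor at a time. It
follows that $G_0(\tilde N_\tau)$ is spanned by bundles associated to
representations of $\prod_i\PGL(m_i)$. This gives the result. Indeed, the
augmentation ideal acts nilpotently, and
$R(\PGL(rm))\to R(\PGL(m))$ is rationally surjective modulo any power of
that ideal, since it multiplies each power sum of Chern roots by $r$.

To prove the claim, let $\Omega$ be the zero scheme in
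$X\times\mathfrak{sl}(m)\times\oV$ of the function
$w(\phi,u)=\tr(\phi\mu(u))$. Any equivariant sheaf $F$ on $\Omega$ gives a
$2$-periodic complex $F\otimes\bigwedge\mathfrak{sl}(m)^*$ with
differential $\partial=\iota_\phi+\mu\wedge{}$, since $\partial^2=w$. The
components of $\phi$ and of $\mu$ are null-homotopic, so the homology
sheaves are sheaves on $X\times\mu^{-1}(0)$. Taking even minus odd
homology and restricting, we obtain a homomorphism
\[
\Theta:G_0^{\GL(m)}(\Omega)\to G_0^{\GL(m)}(X\times C).
\]
It is surjective, for if $F_0$ is a sheaf on $X\times\mu^{-1}(0)$, then
the complex for $\cO_{\mathfrak{sl}(m)}\boxtimes F_0$ is the Koszul
resolution of $F_0$.

There are two kinds of sheaves killed by $\Theta$. The first are those
supported where $u$ is not simple. The second are those of the form
$F'/wF'$, where $w$ is a nonzero divisor on $F'$. Indeed, if
$\partial f=wf'$, then $\partial(f-\partial f')=0$, so
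$w(f-\partial f')=0$ and $f=\partial f'$. Also $\Theta$ sends sheaves
supported on $\phi=0$ into the image of \eqref{e:kirwan}, by homotopy
invariance for $X\times\oV$, and because the components of $\mu$ form a
regular sequence along $C$.

Stratify $\mathfrak{sl}(m)$ by Jordan type, and let $\Delta\ne\{0\}$ be a
stratum. It now suffices to show that the group for $\Omega|_\Delta$ is
spanned by sheaves of the first kind and by pullbacks of sheaves on
$X\times\Delta$. For we can extend a sheaf on $X\times\Delta$ to
$X\times\overline\Delta$ without introducing associated points, and then
its pullback is of the second kind, since $w(\phi,-)\neq0$ for
$\phi\neq0$.

We may replace $\Delta$ by the finite \'etale cover on which the
eigenvalues are numbered. This cover is pulled back from a variety of
eigenvalues, on which the group acts trivially, so the direct image of its
structure sheaf is a unit in rational $K$-theory, and pushforward is
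surjective. The kernels of the powers of $\phi-c$, taken for one
eigenvalue $c$ after another, now define a nontrivial flag. Let
$\mathfrak p$ be its stabilizer in $\mathfrak{gl}(m)$. Since $\phi$ acts
by scalars on the factors of the flag, $\mathfrak p$ is isotropic for the
form $\tr(\phi[-,-])$. The sum of the squares of the dimensions of these
factors is the dimension of the centralizer of $\phi$, so $\mathfrak p$ is
equal to its orthogonal.

The subbundle $L=\mathfrak p^{2g}$ of $\oV$ consists of non-simple
representations. For $u\notin L$, the restriction of $w$ to $u+L$ is a
nonconstant affine-linear function. Thus the complement of $L$ in
$\Omega|_\Delta$ is a torsor for a vector bundle over the complement of
the zero section in $\oV/L$. Its Grothendieck group is therefore spanned
by pullbacks from $X\times\Delta$, as required.
\end{proof}

\section{Global classes}\label{s:classes}
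We say that a reflexive $\cC$-module $F$ on $M$ is \emph{complete} if, for
every $y\in M$, each member of $\cT_y$ is a direct summand of $\hat F_y$.
There may be other summands as well.

\begin{lem}\label{l:complete}
There is a complete module.
\end{lem}

\begin{proof}
Embed $T$ as an open subset of a variety finite over $M$. Extend $E_T$ to
a module on this variety, and take the reflexive hull of its direct image.
The completion at $y$ has $\hat E_t$ as a summand for each $t\in T$
over $y$.
\end{proof}

Throughout the rest of this section $F$ is a complete module and
$\Gamma=\sEnd_\cC(F)$. On $T$ the $\Gamma$-module $P=\sHom_\cC(F,E)$ is
projective, with endomorphism algebra $\Lambda_T$. Thus there is an exact
functor
\[
X\mapsto X^\sharp=\sHom_\Gamma(P,X_T)
\]
from $\Gamma$-modules to $\Lambda_T$-modules. If $t$ lies over $y$, then
the completion of $X^\sharp$ at $t$ has a finite projective resolution,
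and the indecomposable projectives are indexed by $\cT_y$. The alternating
sum of the terms defines a vector $c_y(X)\in\Z^{\cT_y}$, which is
independent of $t$. Recall that $x$ corresponds to the origin of $N$.

\begin{lem}\label{l:span}
The vectors $c_x(X)$ span $\Q^{\cT_x}$.
\end{lem}

\begin{proof}
In this proof hats denote base change to $\hat R=\hat\cO_x$. We identify
$K=\Q^{\cT_x}$ with the rational Grothendieck group of
$\hat\Lambda$-modules, and let $K'$ be the span of the $c_x(X)$. Order the
strata of $N$ by dimension. Fix a stratum $N_\tau$, and let $N_<$ be the
union of the earlier ones. Let $K_e$ be the span of the modules supported
on the union of $\hat N_<$ and a closed subset of
$\hat N_<\cup\hat N_\tau$ of dimension at most $e$. By induction on $\tau$
and $e$, it suffices to show that $K_e\subseteq K'+K_{e-1}$.

The grading of $\Lambda$ filters $\hat\Lambda$. If a $\hat\Lambda$-module
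is given a good filtration, then a graded projective resolution of its
associated graded module lifts to a resolution of the module. Thus the two
have the same class in $K$. This process replaces the support by its
tangent cone, and the strata are conical, so $K_e$ is spanned by
completions of $\Lambda$-modules satisfying the same support condition on
$N$. Now take composition series at the generic points of the support, and
extend scalars along $\pi:\tilde N_\tau\to N_\tau$. We see that
$K_e/K_{e-1}$ is spanned by the classes of extensions to $N_<\cup N_\tau$
of the modules
\begin{equation}\label{e:gen}
\pi_*(\cO_Z\otimes\Lambda_\kappa),
\end{equation}
where $\kappa$ is a label and $Z\subseteq\tilde N_\tau$ is closed and
irreducible of dimension $e$.

On a dense open subset of $\tilde M_\tau$, the pullback of $\Gamma$ modulo
its radical is an Azumaya algebra over a finite \'etale cover, whose
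points are the simple $\Gamma$-modules. Those which correspond to the
summand with label $\kappa$ form a constructible set meeting each fibre
once. After shrinking, this set is a component of the cover. Extending the
corresponding factor of the algebra, we obtain a torsion-free
$\Gamma$-module $\cS$ on $\tilde M_\tau$ such that $\cS^\sharp$ is a
$\Lambda_\kappa$-module of constant positive generic rank.

By Proposition~\ref{p:taut} we can write $[\cO_Z]=\sum_iq_i[\cV_i]$ with
$q_i\in\Q$ and $\cV_i$ tautological. These bundles are also defined on
$\tilde M_\tau$. Let $X_i$ be an extension of the direct image of
$\cV_i\otimes\cS$ to a $\Gamma$-module supported on the closure of
$M_\tau$. Modulo classes supported on $\hat N_<$, the element
$\sum_iq_ic_x(X_i)$ is represented by
\[
\pi_*(\hat\cO_Z\otimes^L\hat\cS^\sharp).
\]
This derived tensor product is taken on a regular scheme, and is supported
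on $\hat Z$. At each generic point of $\hat Z$, the alternating sum of the
lengths of its homology sheaves is the generic rank of $\cS^\sharp$. Since
$\Lambda_\kappa$ is Azumaya, our element is congruent modulo $K_{e-1}$ to
a positive rational multiple of the class of \eqref{e:gen}.
\end{proof}

\begin{lem}\label{l:positive}
There are $\Gamma$-modules $X_1$ and $X_2$ such that all components of
$c_y(X_1)-c_y(X_2)$ are strictly positive, for all $y\in M$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:span} we can achieve this at $x$. In an \'etale
neighbourhood of any point $y$, we can write $E$ as a direct sum of copies
of modules $E_\kappa$ whose completions at $y$ are the members of $\cT_y$.
We can also resolve the $X_i^\sharp$ by the corresponding projective
modules. At a nearby point $y'$, every member of $\cT_{y'}$ is a summand
of some $E_\kappa$. Thus positivity is an open condition. If $y'$ is in
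the same stratum as $y$, then Lemma~\ref{l:compat} shows that the
$E_\kappa$ remain indecomposable and non-isomorphic at $y'$, so the
components of our vector are unchanged. The positive locus therefore meets
each stratum in an open and closed subset. Since each stratum is connected
and has $x$ in its closure, this locus is all of $M$.
\end{proof}

\begin{lem}\label{l:pair}
There are $\cC$-modules $F_1$ and $F_2$ on $M$, each locally a summand of
a finite direct sum of copies of $F$, such that for all $y\in M$ we have
\[
\hat F_{1,y}\cong\hat F_{2,y}\oplus D_y,
\]
where the indecomposable summands of $D_y$ are exactly the members
of $\cT_y$.
\end{lem}

\begin{proof}
For a $\Gamma$-module $X$, the complex $X^\sharp\otimes^L_{\Lambda_T}P$ is
perfect over $\Gamma_T$, because $\Lambda_T$ has finite global dimension.
Its natural map to $X_T$ is universal among maps from objects of the thick
subcategory generated by $P$. By Lemma~\ref{l:compat} the two pullbacks of
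$P$ to $T\times_MT$ generate the same subcategory, so this complex has a
canonical descent datum. It has no negative self-extensions, even locally,
since $-\otimes^LP$ is fully faithful. By \cite[Th\'eor\`eme 3.2.4]{BBD}
it descends to a perfect complex of $\Gamma$-modules on $M$. As $M$ is
quasi-projective, this is represented by a bounded complex of locally
projective modules. In the alternating sum of its terms at $y$, the
projectives indexed by $\cT_y$ have multiplicities $c_y(X)$, and all other
indecomposable projectives have multiplicity zero.

Apply this to the modules of Lemma~\ref{l:positive}. Let $P_1$ be the sum
of the even terms for $X_1$ and the odd terms for $X_2$, and let $P_2$ be
the sum of the remaining terms. Then the modules
$F_i=P_i\otimes_\Gamma F$ are as required.
\end{proof}

\section{Proof of Theorem \ref{t:global}}
If $F$ is complete, let $Z(F)$ be the set of points $y$ for which
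$\hat F_y$ has an indecomposable summand not in $\cT_y$. It is closed,
since its inverse image in $T$ is the support of the cokernel of the
composition map
\[
\sHom_\cC(E,F)\otimes\sHom_\cC(F,E)\to\Gamma_T .
\]
If $Z(F)$ is empty, then each completion of $\Gamma=\sEnd_\cC(F)$ is
Morita equivalent, over $\hat\cO_y$, to a completion of $\Lambda$. Thus
$\Gamma$ is a twisted noncommutative crepant resolution of $M$. By
Lemma~\ref{l:complete} and noetherian induction, it suffices to show that
if $z\in Z(F)$, then there is a complete module $F'$ with
$Z(F')\subseteq Z(F)\setminus\{z\}$.

Take $F_1$ and $F_2$ as in Lemma~\ref{l:pair}, and let
$P_i=\sHom_\cC(F,F_i)$. After tensoring $F_2$ with a power of an ample
line bundle, we may assume that $\sHom_\cC(F_1,F_2)$ is generated by a
finite-dimensional space of sections. Let
\[
\phi:F_1^k\to F_2^k
\]
be a general $k\times k$ matrix with entries in this space, and let
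$\phi'$ be its restriction to $F_1^{k-1}$. We claim that if $k$ is large
enough, then for every $y\in M$, any map from a member of $\cT_y$ to
$\hat F_{2,y}^k$ factors through $\phi'$.

Suppose that this fails at $y$. Then the cokernel of $P_1^{k-1}\to P_2^k$,
taken modulo $\m_y$, has a composition factor corresponding to a member of
$\cT_y$. It therefore has a nonzero map to the injective hull of this
simple module over $\Gamma/\m_y\Gamma$. The image $L$ contains the simple
module, and there is a surjection $f:P_2^k\to L$ with $f\phi'=0$.

The dimension of $L$ is at most that of $\Gamma/\m_y\Gamma$, which is
bounded on $M$. Thus the possible pairs $(y,L)$ are parametrized by a
scheme of finite type, of dimension $d$ say, which does not depend on $k$.
The numbers $h_i=\dim\Hom_\Gamma(P_i,L)$ are also bounded, and
$h_1\ge h_2+1$ by Lemma~\ref{l:pair}. Given $(y,L)$, the map $f$ depends
on $kh_2$ parameters. Given $f$, the linear map sending $\phi'$ to
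$f\phi'\in\Hom(P_1^{k-1},L)$ is surjective, by projectivity and global
generation. Hence the matrices for which the claim fails form a set of
codimension at least
\[
(k-1)h_1-kh_2-d\ge k-h_1-d .
\]
This is positive for large $k$, which proves the claim.

Let $F'$ be the kernel of $\phi$. It is reflexive. If $X\in\cT_y$, then
there is a split monomorphism $i$ from $X$ into the last copy of
$\hat F_{1,y}$, and by the claim $\phi i=\phi'\psi$ for some $\psi$. Now
$(-\psi,i)$ is a split monomorphism into $\hat F_{1,y}^k$ with image in
$\hat F'_y$. Thus $F'$ is complete.

If $y\notin Z(F)$, then all indecomposable summands of $\hat F_{1,y}$ and
$\hat F_{2,y}$ are in $\cT_y$. The claim shows that $\phi$ is a split
epimorphism at $y$, so $y\notin Z(F')$. Finally, it is an open condition
on $\phi$ to be a split epimorphism at $z$, and it is nonempty because
$\hat F_{2,z}$ is a summand of $\hat F_{1,z}$. Thus $\hat F'_z\cong D_z^k$
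by the Krull-Schmidt theorem, and $z\notin Z(F')$, as required. \qed

\end{document}
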